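\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newcommand{\KVar}{\operatorname{K}_0(\mathit{Var}_k)}
\newcommand{\Bl}[2]{\operatorname{Bl}_{#1}#2}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{step}{Step}

\begin{document}
\title[The universal Euler characteristic from resolution]{The universal Euler characteristic from resolution of singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

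\begin{abstract}
We deduce Bittner's presentation of the Grothendieck group of varieties in characteristic zero from resolution of singularities. The weak factorization theorem is not assumed. We prove the part of it that is needed by an induction on the orders of the stabilizers of a $\Gm$-action, with no toric or toroidal geometry.
\end{abstract}
\maketitle

\section{Introduction}
Fix a field $k$ of characteristic zero. An \emph{Euler characteristic with compact support} is an isomorphism invariant $e$ of $k$-varieties, with values in an abelian group, that satisfies $e(X)=e(X-Y)+e(Y)$ whenever $Y$ is closed in $X$. The target of the universal one is the Grothendieck group $\KVar$. Bittner proved in~\cite[Theorem~3.1]{Bittner} that smooth projective varieties generate this group, and that all relations between them follow from $[\emptyset]=0$ and
$$[\Bl{Y}{X}]-[E]=[X]-[Y],$$
where $Y\subset X$ is smooth and closed and $E$ is the exceptional divisor. In this note we give a simpler proof of her theorem, including all its variants (Theorem~\ref{main}).

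The difficulty of the theorem lies in the weak factorization of birational maps, due to W{\l}odarczyk~\cite{Wtoroidal} and to Abramovich, Karu, Matsuki and W{\l}odarczyk~\cite{AKMW}. Bittner quotes it, with its refinement for normal crossings divisors, and the later accounts known to us, such as~\cite{NO}, rest on it as well. Its proofs begin with a birational cobordism. This is a smooth $\Gm$-variety whose various quotients interpolate between two given birational varieties. Finite stabilizers make these quotients singular, and the hard part is to get rid of them. In~\cite{AKMW} this is done by torification and toroidal factorization. In~\cite{Wtoroidal} and in its streamlined version~\cite{Wsimple}, the simplest proof we know of, Morelli's $\pi$-desingularization of fans~\cite{Morelli} is carried out in \'etale toric charts and then globalized.

We replace this part by one construction. Let $m$ be the largest order of a finite stabilizer. To a graded ring $A$ we attach the ring
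$$\widetilde{A}=A_0\bigl[\,u,\ A_w\,u^{-\lceil w/m\rceil}\ (w\in\ZZ)\,\bigr]\subset A[u^{\pm1}].$$
It is smooth if $A$ is, and it has a second grading. The degrees of its generators show that it provides a detour on which all finite stabilizers have order less than $m$. This gives a factorization theorem (Theorem~\ref{fact}) with no statement about normal crossings. None is needed, because in Section~\ref{univ} we construct the Euler characteristic by induction on the dimension and not by a formula in the boundary strata.

Several ingredients are borrowed. Birational cobordisms are due to W{\l}odarczyk~\cite{Wcob}, following Morelli. Ours is an affine version of the one in~\cite{AKMW}. As there and in the note~\cite{HK} of Hu and Keel, it is cut into pieces by variation of quotients~\cite{DH,Thaddeus}, which we describe by the orbit cones of~\cite{BH}. Lemmas~\ref{flip} and~\ref{slide} are standard in that theory. Morelli's algorithm also works by lowering the largest stabilizer order. On quotients our operation $\Phi$ is a weighted blow-up of the kind used by Fujiki~\cite{Fujiki} to resolve cyclic quotient singularities; compare~\cite{Bergh,Buonerba}. We prove that $\widetilde A$ is smooth by viewing it as the fixed locus in a Weil restriction, a device of Edixhoven~\cite{Edixhoven}. The induction on the dimension follows the construction of the stable birational measure by Larsen and Lunts~\cite{LL}. What appears to be new is the reduction from $m$ to $m-1$ in Steps~\ref{sflat}--\ref{slower} of Section~\ref{secfact}.

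\subsection*{Conventions:}
Varieties are reduced $k$-schemes of finite type and may be reducible. In Sections~\ref{actions} and~\ref{secfact} they are separated. A \emph{smooth blow-up} is the blow-up of a smooth variety along a smooth closed subvariety. Beyond textbook facts we use only Hironaka's theorems, in the following form (see~\cite[Theorems~3.35, 3.36 and Proposition~3.9.1]{Kollar}).
\begin{itemize}
\item[(R)] An integral separated variety with a (possibly trivial) $\Gm$-action has an invariant ideal sheaf, trivial on the smooth locus, whose blow-up is smooth.
\item[(P)] A nonzero ideal sheaf on a smooth connected separated variety becomes invertible after finitely many smooth blow-ups with nowhere dense centers.
\end{itemize}
Functorial resolution is usually stated as a sequence of blow-ups with invariant centers over the singular locus. This gives (R), because $\pi:\Bl{I}{W}\to W$ composed with the blow-up of an ideal $I'$ on $\Bl{I}{W}$ is the blow-up of $I\cdot\pi_*(I^nI')$ for $n\gg0$.

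\section{Actions of the multiplicative group}
\label{actions}
Let $A$ be a $\ZZ$-graded $k$-algebra and let $m\ge1$. For $f\in A_w$ put
$$f'=f\,u^{-\lceil w/m\rceil}\in A[u^{\pm1}],$$
and let $\widetilde{A}$ be the subalgebra generated by $u$ and all the $f'$. As $(fg)'$ is either $f'g'$ or $uf'g'$, it is enough to let $f$ run through a set of homogeneous generators of $A$. For example, a polynomial ring in homogeneous variables $x_i$ gives the polynomial ring in $u$ and the $x_i'$.

\begin{lem}
\label{smooth}
If $A$ is smooth over $k$, then so are
$$\text{\rm(a)}\ \ A/(A_w:w<0),\qquad\text{\rm(b)}\ \ A/(A_w:m\nmid w),\qquad\text{\rm(c)}\ \ \widetilde{A}.$$
If moreover $J\subset A$ is a homogeneous ideal with $A/J$ smooth, then the kernel of $\widetilde{A}\to\widetilde{A/J}$ is generated by the $f'$ with $f\in J$ homogeneous.
\end{lem}

Parts (a) and (b) are the classical smoothness of attracting loci and of fixed loci; compare~\cite{BB,Edixhoven}.

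\begin{proof}
Consider gradings by $\ZZ$ or by $\ZZ/m$. If $N$ is a homogeneous ideal of square zero in a graded $k$-algebra $D$, then every graded homomorphism $A\to D/N$ has a graded lift to $D$. Indeed, some lift exists because $A$ is smooth, and its degree preserving part is multiplicative because $N^2=0$.

The $R$-points of (a) are the $\ZZ$-graded homomorphisms $A\to R[s]$, where $\deg s=1$. Those of (b) are the $\ZZ/m$-graded homomorphisms $A\to R$, with $R$ in degree zero. So both algebras satisfy the infinitesimal criterion for smoothness.

For a $k[u]$-algebra $R$ let $F(R)$ be the set of $\ZZ/m$-graded homomorphisms
$$\varphi:A\longrightarrow R[s]/(s^m-u),\qquad \deg s=-1.$$
For $f\in A_w$ we have $\varphi(f)=c(f)\,s^{m\lceil w/m\rceil-w}$ with a unique $c(f)\in R$. Hence $F$ is represented by a $k[u]$-algebra $C$ of finite type, generated by the $c(f)$: the homogeneous generators and relations of $A$ give generators and relations for $C$. By the lifting property $C$ is smooth over $k[u]$. In particular it is flat, so $C\subset C[u^{-1}]$. If $u$ is invertible in $R$, then passing from $\varphi$ to
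$$f\longmapsto s^w\varphi(f)=c(f)\,u^{\lceil w/m\rceil}$$
identifies $F(R)$ with $\Hom_{k\text{-alg}}(A,R)$. Thus $C[u^{-1}]=A[u^{\pm1}]$ with $c(f)=f'$, and $C=\widetilde{A}$. The last assertion follows because $\varphi$ factors through $A/J$ exactly when $c(f)=0$ for all homogeneous $f\in J$.
\end{proof}

\begin{defi}
A \emph{$\ZZ^r$-graded variety} is an integral variety $P=\Spec_S\cR$, where $\cR$ is a finitely generated $\ZZ^r$-graded quasi-coherent algebra on a variety $S$ and $\cR_0=\cO_S$. We call $S$ the \emph{quotient} of $P$; it is the categorical quotient by $\Gm^r$. A \emph{function of degree $d$} is a local section of $\cR_d$.
\end{defi}

For $p\in P$ let $C(p)\subset\QQ^r$ be the convex cone spanned by the degrees of the functions that do not vanish at $p$. Homogeneous generators of $\cR$ suffice to span it, so these cones are polyhedral and finite in number. For $0\ne\theta\in\QQ^r$ put
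$$P(\theta)=\{p\in P:\theta\in C(p)\}.$$
This is the union of the open sets $\{f\neq0\}$, where the degree of $f$ is a positive multiple of $\theta$. If it is not empty, it is a graded variety whose quotient $\Proj\bigoplus_{n\ge0}\cR_{n\theta}$ is projective over $S$. Inverting such an $f$ replaces $C(p)$ by $C(p)+\QQ\theta$. Now a polyhedral cone $C$ contains $\theta+\eps\eta$ for all small $\eps>0$ if and only if $\theta\in C$ and $\eta\in C+\QQ\theta$. Therefore
\begin{equation}
\label{perturb}
P(\theta)(\eta)=P(\theta+\eps\eta)\qquad\text{for all small rational }\eps>0.
\end{equation}
For $r=1$ we write $P_\pm=P(\pm1)$. These two open sets contain no fixed points.

\begin{lem}
\label{flip}
Let $P=\Spec_S\cR$ be a smooth $\ZZ$-graded variety such that $\cR_1$ and $\cR_{-1}$ are nonzero and generate $\cR$. Then $P_+$ and $P_-$ are $\Gm$-torsors over their quotients $S_+$ and $S_-$, which are smooth. The ideal $K=\cR_1\cR_{-1}\subset\cO_S$ cuts out smooth subvarieties of $S_+$ and $S_-$, and the blow-ups along these are both equal to $\Bl{K}{S}$.
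\end{lem}

\begin{proof}
We may assume $P=\Spec R$. For $0\ne f\in R_1$ the ring $R[1/f]$ is the ring of Laurent polynomials in $f$ over $R_0[R_1/f]$. So $P_+\to S_+$ is a torsor and $S_+$ is smooth. In $R[1/f]$ the ideal generated by $K$ is $(R_w:w<0)$, so $K$ cuts out a smooth subvariety of $S_+$ by Lemma~\ref{smooth}(a). In $R_0[R_1/f]$ it generates the same ideal as $fR_{-1}$. Hence the blow-up has the charts
$$R_0[R_1/f,\,R_{-1}/g]=R_0[K/fg],\qquad 0\neq g\in R_{-1},$$
and these are the charts of $\Bl{K}{S}$. The same applies to $S_-$.
\end{proof}

Now let $r=2$. We call the entries of a degree $(w,h)$ its \emph{weight} and its \emph{height}. Suppose that $\cR$ is generated in heights $-1$, $0$ and $1$, and let $Q^0$ be the spectrum of its part of height zero. For $h=\pm1$, the locus in $P$ where some function of height $h$ is nonzero is a torsor under the second factor of $\Gm^2$. Its base is
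$$Q^h=\Proj_{Q^0}\textstyle\bigoplus_{n\ge0}\cR_{\bullet,nh},$$
on which the first factor still acts. For $t\in\QQ$ this torsor contains $P(t,h)$, and we denote the image of $P(t,h)$ by $Q^h(t)$. It is open in $Q^h$. If it is not empty, it is a $\ZZ$-graded variety, whose functions are the functions of height zero on $P(t,h)$.

\begin{lem}
\label{slide}
\begin{itemize}
\item[(a)] The set $Q^h(t)$ changes at only finitely many values of $t$, all rational, and $Q^h(t)_\pm=Q^h(t\pm\eps)$ for small $\eps>0$.
\item[(b)] For $\pm t\gg0$ the set $Q^h(t)$ is the preimage of $(Q^0)_\pm$ in $Q^h$.
\end{itemize}
\end{lem}

\begin{proof}
Part (a) follows from the finiteness of the set of cones and from~\eqref{perturb} with $\theta=(t,h)$ and $\eta=(\pm1,0)$. For (b) take $\theta=(\pm1,0)$ and $\eta=(0,h)$. Then $P(\theta)$ is the preimage of $(Q^0)_\pm$, and $\eta\in C(p)+\QQ\theta$ means that some function of height $h$ is nonzero at $p$.
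\end{proof}

\begin{defi}
The \emph{level} of a $\Gm$-variety is the largest order of a finite stabilizer of a geometric point.
\end{defi}

Where a function of degree $w\neq0$ does not vanish, the stabilizer lies in $\mu_{|w|}$. So the spectrum of a ring generated in degrees $|w|\le m$ has level at most $m$. For smooth varieties there is a converse.

\begin{lem}
\label{gen}
Let $W=\Spec_S\cA$ be a smooth $\ZZ$-graded variety of level at most $m$. Then $\cA$ is generated by the $\cA_w$ with $|w|\le m$. If $W$ has no fixed points, then locally on $S$ there is a unit of some degree $d$ with $1\le d\le m$, and so $W_+=W_-=W$.
\end{lem}

\begin{proof}
Let $A$ be a stalk of $\cA$ and let $\fm$ be the maximal ideal of $A_0$. The ideals $N=(A_v:v\ne0)$ and $N^{(d)}=(A_v:d\nmid v)$ define the fixed loci of $\Gm$ and of $\mu_d$.

Suppose that the degrees of the homogeneous units of $A$ form the group $d\ZZ$ with $d>0$. Then $A_vA_{-v}\subset\fm$ for $d\nmid v$, so $N^{(d)}\ne A$. A point of its zero set has stabilizer $\mu_d$, hence $d\le m$. A unit of degree $d$, its inverse and the $A_w$ with $-d<w\le0$ generate $A$.

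Otherwise all homogeneous units have degree zero. Then $N\cap A_0\subset\fm$, and $W$ has a fixed point. Choose a minimal set of homogeneous generators of $A$ over $A_0$, and suppose that one of them, $f$, has degree $\pm d$ with $d>m$. The ideal $N^{(d)}$ is radical by Lemma~\ref{smooth}(b), and it has the same zeros as $N$ because $d$ exceeds the level. So $f\in N^{(d)}$, that is, $f\in\sum_{d\nmid v}A_vA_{\pm d-v}\subset N^2$. Thus $f$ is an $A_0$-linear combination of monomials in the generators that have degree $\pm d$ and at least two factors. Those containing $f$ lie in $(N\cap A_0)f\subset\fm f$. Hence $f$ is a polynomial in the other generators, a contradiction.
\end{proof}

\section{The factorization theorem}
\label{secfact}

\begin{thm}
\label{fact}
Let $X$ be a smooth connected variety and let $I\subset\cO_X$ be a nonzero ideal such that $X'=\Bl{I}{X}$ is smooth. Let $U$ be the complement of the zero set of $I$. Then there are smooth connected varieties $X=X_0,X_1,\dots,X_l=X'$, projective over $X$, such that of any two consecutive ones, one is a smooth blow-up of the other over $X$, with center lying over $X-U$.
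\end{thm}

The proof occupies this section. We work with $\Gm$-varieties throughout and pass to quotients only at the end.

\begin{defi}
A \emph{model} is a smooth $\ZZ$-graded variety $W$ with a projective morphism from its quotient to $X$, such that the part of $W$ over $U$ is the trivial torsor $U\times\Gm$. There are two kinds of \emph{moves}, which may be made in either direction.
\begin{itemize}
\item A \emph{wall move} replaces a model $W$ by $W_+$ or by $W_-$.
\item A \emph{blow-up move} replaces a model $V$ without fixed points by $\Bl{Y}{V}$, where $Y$ is a smooth invariant closed subvariety lying over $X-U$.
\end{itemize}
A move has \emph{level at most $m$} if both its models do. We write $W\sim_mW'$ if $W$ and $W'$ are joined by a chain of such moves.
\end{defi}

Clearly $W_+$ and $W_-$ are models. The variety $\Bl{Y}{V}$ has no fixed points and its level is at most that of $V$, since stabilizers can only shrink. That it is a model follows from $V=V_+$ and the first step.

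\begin{step}
\label{sslide}
Let $W$ satisfy the conditions on a model except perhaps smoothness. Let $J$ be an invariant ideal, trivial over $U$, such that $\Bl{J}{W}$ is smooth of level at most $m$. Then the preimages of $W_+$ and $W_-$ in $\Bl{J}{W}$ are models, and they are joined by wall moves of level at most $m$.
\end{step}

\begin{proof}
Apply Lemma~\ref{slide} to the Rees algebra $\bigoplus_{n\ge0}J^n$, with $J^n$ in height $n$. Here $Q^0=W$ and $Q^1=\Bl{J}{W}$. Each $Q^1(t)$ is open in $Q^1$ and contains $U\times\Gm$, so it is a model of level at most $m$. By (a) these models are joined by wall moves, and by (b) the two preimages are among them.
\end{proof}

\begin{step}
\label{sstart}
For some $m$ there is a model $V'$, a $\Gm$-torsor over $X'$, with $X\times\Gm\sim_mV'$.
\end{step}

\begin{proof}
Let $W=\Spec_X\cO_X[x,Ix^{-1}]$ with $\deg x=1$. Then $W_+=X\times\Gm$, and $V'=W_-$ is a torsor over $\Proj\bigoplus I^n=X'$. Both are smooth, so the resolution $\Bl{J}{W}$ given by (R) does not change them. It is covered by finitely many invariant affine charts, so its level is finite. Apply Step~\ref{sslide}.
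\end{proof}

We now fix $m\ge2$ and show how to lower it. Let $W=\Spec_S\cA$ be a model of level at most $m$. Grade $\cA[u^{\pm1}]$ by placing $\cA_w$ in degree $(w,0)$ and $u$ in degree $(0,-1)$. The construction $A\mapsto\widetilde A$ commutes with localization in degree zero, so by Lemma~\ref{smooth} it gives a smooth $\ZZ^2$-graded variety $\widetilde{W}=\Spec_S\widetilde{\cA}$. Let $\cA^\flat\subset\cA$ be the part of $\widetilde{\cA}$ of height zero, and put $W^\flat=\Spec_S\cA^\flat$.

\begin{step}
\label{sflat}
Let $V$ be a model of level at most $m$ without fixed points. Then $V^\flat$ is a model of level at most $m$ with $(V^\flat)_+=V$, and
$$\Phi(V):=(V^\flat)_-$$
has level at most $m-1$. If $V$ has level at most $m-1$, then $\Phi(V)=V$.
\end{step}

\begin{proof}
Working locally on the quotient, we may assume by Lemma~\ref{gen} that $V=\Spec A$ has a unit $z$ of degree $d$ with $1\le d\le m$.

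If $d<m$, then $z'\cdot(z^{-1})'=u^{-1}$. So $\widetilde{A}=A[u^{\pm1}]$ and $A^\flat=A$, and the level is at most $d$. This case applies over $U$, and it applies everywhere if $V$ has level at most $m-1$.

If $d=m$, then $A$ is generated by $z^{\pm1}$ and the $A_w$ with $-m<w\le0$. For $f$ in such an $A_w$ we have $f'=f$. Furthermore $z'=z/u$ is a unit of height one, with inverse $(z^{-1})'$, and $u=z/z'$. Therefore
\begin{equation}
\label{flat}
\widetilde{A}=A^\flat[z'^{\,\pm1}],\qquad A^\flat=A_0[z,A_{-1},\dots,A_{-(m-1)}].
\end{equation}
By the first equality $A^\flat$ is smooth. By the second it has level at most $m$, and $(V^\flat)_+=\{z\ne0\}=V$. At each point of $(V^\flat)_-$ some function of degree $w$ with $-m<w<0$ is nonzero, so $(V^\flat)_-$ has level at most $m-1$.
\end{proof}

The next step is the heart of the proof.

\begin{step}
\label{swall}
If $W$ is a model of level at most $m$, then $\Phi(W_+)\sim_{m-1}\Phi(W_-)$.
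\end{step}

\begin{proof}
By Lemma~\ref{gen} the algebra $\widetilde{\cA}$ is generated by functions of the degrees
\begin{equation}
\label{degrees}
(a,1)\ \ (0<a\le m),\qquad(-b,0)\ \ (0\le b<m),\qquad(-m,-1),\qquad(0,-1).
\end{equation}
So Lemma~\ref{slide} applies to $P=\widetilde{W}$, with $Q^0=W^\flat$. As $P$ is smooth and equals $U\times\Gm^2$ over $U$, all the $Q^h(t)$ are models.

First we find $\Phi(W_\pm)$ among them. The functions of degree $n(m,1)$ on $P$ are the $f'$ with $f\in\cA_{nm}$. For such an $f$ we have $(fg)'=f'g'$ for all homogeneous $g$, so that $\widetilde{\cA}[1/f']=\widetilde{\cA[1/f]}$. The sets $\{f\neq0\}$ with $n>0$ cover $W_+$, and those with $n<0$ cover $W_-$. Taking parts of height zero gives $Q^1(m)=(W_+)^\flat$ and $Q^{-1}(-m)=(W_-)^\flat$. Hence
$$\Phi(W_+)=Q^1(m-\eps),\qquad\Phi(W_-)=Q^{-1}(-m-\eps).$$

Next we show that $Q^h(t)$ has level at most $m-1$ whenever $t<hm$. The linear form $(w,j)\mapsto mj-w$ is positive on $(t,h)$. So at each point of $P(t,h)$ there is a nonvanishing generator $g$ on whose degree this form is positive. By~\eqref{degrees} that degree is $(-b,0)$ with $0<b<m$, or $(a,1)$ with $0<a<m$. In the first case the stabilizer of the image point in $Q^h(t)$ lies in $\mu_b$. In the second case the quotient of $\{g\neq0\}$ by the second factor of $\Gm^2$ has its ring generated by the elements $f/g^j$, where $f$ is a generator of height $j$. For the four kinds of generators in~\eqref{degrees} their weights are
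$$a'-a\ \ (0<a'\le m),\qquad-b,\qquad a-m,\qquad a.$$
All of these have absolute value less than $m$, which proves the bound.

By Lemma~\ref{slide} we now have $\Phi(W_\pm)\sim_{m-1}Q^{\pm1}(t)$ for $t\ll0$, and these two models are the parts of $Q^{1}$ and $Q^{-1}$ over $(W^\flat)_-$. In particular they have no fixed points. Apply Lemma~\ref{flip} to $P$, graded by height alone. It shows that $Q^1$ and $Q^{-1}$ have a common smooth blow-up over $W^\flat$. The ideal $K$ is homogeneous for the weight and trivial over $U$, so the centers are invariant and lie over $X-U$. Restricting to $(W^\flat)_-$ we get two blow-up moves of level at most $m-1$ that join $Q^1(t)$ to $Q^{-1}(t)$.
\end{proof}

\begin{step}
\label{sblow}
A blow-up move of level at most $m$ can be replaced by wall moves of level at most $m$ and one blow-up move of level at most $m-1$.
\end{step}

\begin{proof}
Let $Y\subset V$ be the center and let $\overline{Y}$ be its closure in $V^\flat$. We claim that $\overline{Y}$ is smooth and that $\Bl{\overline{Y}}{V^\flat}$ has level at most $m$.

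This is clear where $V^\flat=V$, so we may assume that $V=\Spec A$ has a unit $z$ of degree $m$. Let $J$ be the ideal of $Y$. The formulas~\eqref{flat} hold for $A/J$ as well. Thus $(A/J)^\flat$ is smooth, and it is the image of $A^\flat$ in $A/J$, which is the ring of $\overline{Y}$. By Lemma~\ref{smooth} the kernel of $\widetilde{A}\to\widetilde{A/J}$ is generated by the $f'$ with $f\in J_w$. Multiplying $f$ by $z^{\pm1}$ changes $f'$ by a unit, so we need only take $-m<w\le0$, where $f'=f$ has height zero. Hence the ideal of $\overline{Y}$ in $A^\flat$ is generated in these degrees. The charts of the blow-up are generated over $A^\flat$ by ratios of two such generators, and their degrees have absolute value less than $m$. This proves the claim.

Two wall moves lead from $V$ through $V^\flat$ to $\Phi(V)$. Blowing up $\overline{Y}\cap\Phi(V)$ is a move of level at most $m-1$, and its result is the preimage of $(V^\flat)_-$ in $\Bl{\overline{Y}}{V^\flat}$. By Step~\ref{sslide}, wall moves of level at most $m$ lead from there to the preimage of $(V^\flat)_+$, which is $\Bl{Y}{V}$.
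\end{proof}

\begin{step}
\label{slower}
Let $V$ and $V'$ be models of level at most $m-1$ without fixed points. If $V\sim_mV'$, then $V\sim_{m-1}V'$.
\end{step}

\begin{proof}
By Step~\ref{sblow} we may assume that all blow-up moves in the chain have level at most $m-1$. Replace each model $W$ of the chain by $\Phi(W_+)$. By Step~\ref{sflat} this changes neither the two ends nor the blow-up moves. The two models of a wall move from $W$ to $W_+$ become equal. Those of a wall move from $W$ to $W_-$ become $\Phi(W_+)$ and $\Phi(W_-)$, which are joined by Step~\ref{swall}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fact}]
Steps~\ref{sstart} and~\ref{slower} give a chain of moves of level one from $X\times\Gm$ to a torsor over $X'$. By Lemma~\ref{gen}, Lemma~\ref{flip} applies to every model $W$ in this chain. Attach to $W$ the quotient $S_+$ of $W_+$, which is smooth over $k$ and projective over $X$. A wall move either preserves $S_+$ or replaces it by $S_-$, and these two have a common smooth blow-up with centers over $X-U$. In a blow-up move $V$ is a torsor over its quotient $S$. So the center is the preimage of a smooth subvariety $Z\subset S$, and the new quotient is $\Bl{Z}{S}$.
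\end{proof}

\section{The presentations of the Grothendieck group}
\label{univ}

\begin{thm}[Bittner]
\label{main}
Each of the following is a presentation of the abelian group $\KVar$.
\begin{itemize}
\item[(sm)] The generators are the isomorphism classes of smooth varieties. The relations are $[X]=[X-Y]+[Y]$ for $Y\subset X$ smooth and closed.
\item[(bl)] The generators are the isomorphism classes of smooth complete varieties. The relations are $[\emptyset]=0$ and $[\Bl{Y}{X}]-[E]=[X]-[Y]$ for $Y\subset X$ smooth and closed, with exceptional divisor $E$.
\end{itemize}
This remains true if only quasi-projective varieties are admitted in (sm), or only projective ones in (bl). In each of these four presentations one may also admit only connected (possibly empty) varieties.
\end{thm}

Let $B$ be the group defined by (bl) with connected projective varieties. We define the class in $B$ of any smooth projective variety as the sum of the classes of its components.

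\setcounter{step}{0}
\begin{step}
\label{seuler}
There is a $B$-valued Euler characteristic with compact support $e$ such that $e(X)=[X]$ for all smooth projective $X$.
\end{step}

\begin{proof}
Start with $e(\emptyset)=0$, and suppose that $e$ has been constructed with these properties in dimensions less than $n$. Call an $n$-dimensional variety $U$ \emph{small} if it has an open embedding into a smooth connected projective variety $X$. By (R) every smooth connected affine variety of dimension $n$ is small. Put $e(U,X)=[X]-e(X-U)$. For a dense open $U'\subset U$, additivity in lower dimensions gives
\begin{equation}
\label{shrink}
e(U,X)=e(U',X)+e(U-U').
\end{equation}
So for two completions $X$ and $X'$ the difference $e(U,X)-e(U,X')$ depends only on the birational map $X\dashrightarrow X'$, and it is additive under composition of birational maps.

We claim that this difference is zero. By resolving the graph we reduce to a birational morphism $X'\to X$, which is the blow-up of an ideal~\cite[Theorem~II.7.17]{Hartshorne}. By Theorem~\ref{fact} we reduce to a smooth blow-up $X'=\Bl{Y}{X}$. We may take $Y$ connected, as its components can be blown up in turn. For $U=X-Y$ the difference is then $[X]-[Y]-[X']+[E]=0$. Hence $e(U):=e(U,X)$ depends only on the isomorphism class of $U$.

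Let $Z$ be any variety of dimension at most $n$. Choose disjoint small open subsets $U_i$, one in each $n$-dimensional irreducible component, and set
$$e(Z)=\sum e(U_i)+e\bigl(Z-\textstyle\bigcup U_i\bigr).$$
By~\eqref{shrink} this does not change when the $U_i$ shrink, so it is independent of their choice. It extends the previous $e$, and it equals $[Z]$ if $Z$ is smooth and projective. If $Y\subset Z$ is closed, choose each $U_i$ inside $Y$ or disjoint from $Y$. Then $e(Z)=e(Z-Y)+e(Y)$ follows from additivity on $Z-\bigcup U_i$, which has dimension less than $n$.
\end{proof}

Let $K$ be $\KVar$ or the group defined by any of the eight presentations in the theorem. The defining relations of $B$ hold in $K$, either by definition or because $\Bl{Y}{X}-E\cong X-Y$. In the same way those of $K$ hold in $\KVar$. So there are natural homomorphisms
$$B\longrightarrow K\longrightarrow\KVar.$$

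\begin{step}
\label{sonto}
The homomorphism $B\to K$ is surjective.
\end{step}

\begin{proof}
Each $K$ is generated by those of its generators that are smooth and connected. For $\KVar$ this follows by stratification, and in the other cases by removing or blowing up a component. Let $X$ be such a generator. By induction on its dimension we may compute modulo generators of smaller dimension.

Suppose that $K$ is $\KVar$ or of type (sm). Then $[X]\equiv[U]$ for every dense open $U\subset X$. To see this, filter $X-U$ by its iterated singular loci and remove the connected components of the strata one at a time, beginning with the deepest. Take $U$ affine and let $\overline{U}$ be a smooth projective completion. Then $[X]\equiv[U]\equiv[\overline{U}]$, and $[\overline U]$ comes from $B$.

Suppose that $K$ is of type (bl). If $X$ is projective there is nothing to prove. Otherwise Chow's lemma gives a birational morphism $X_1\to X$ with $X_1\subset\mathbb{P}^N$ projective. Apply (P) to the base ideal of $X\dashrightarrow\mathbb{P}^N$. We get a composite $X_2\to X$ of smooth blow-ups with connected centers that factors through $X_1$. As $X_2$ is projective over $X$, it is projective over $X_1$ and hence over $k$. The blow-up relations give $[X]\equiv[X_2]$.
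\end{proof}

By Step~\ref{seuler} the map $B\to\KVar$ has a left inverse, and by Step~\ref{sonto} it is surjective. So it is an isomorphism. It factors through the surjection $B\to K$, and therefore $K\to\KVar$ is an isomorphism for every $K$. Theorem~\ref{main} follows. \qed

\begin{thebibliography}{99}

\bibitem{AKMW}
D.~Abramovich, K.~Karu, K.~Matsuki and J.~W{\l}odarczyk, \emph{Torification and factorization of birational maps}, J. Amer. Math. Soc. \textbf{15} (2002), 531--572.

\bibitem{BH}
F.~Berchtold and J.~Hausen, \emph{GIT equivalence beyond the ample cone}, Michigan Math. J. \textbf{54} (2006), 483--515.

\bibitem{Bergh}
D.~Bergh, \emph{Functorial destackification of tame stacks with abelian stabilisers}, Compos. Math. \textbf{153} (2017), 1257--1315.

\bibitem{BB}
A.~Bia{\l}ynicki-Birula, \emph{Some theorems on actions of algebraic groups}, Ann. of Math. (2) \textbf{98} (1973), 480--497.

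\bibitem{Bittner}
F.~Bittner, \emph{The universal Euler characteristic for varieties of characteristic zero}, Compos. Math. \textbf{140} (2004), 1011--1032; arXiv:math/0111062.

\bibitem{Buonerba}
F.~Buonerba, \emph{Functorial resolution of tame quotient singularities in positive characteristic}, arXiv:1511.00550.

\bibitem{DH}
I.~Dolgachev and Y.~Hu, \emph{Variation of geometric invariant theory quotients}, Publ. Math. IH\'ES \textbf{87} (1998), 5--56.

\bibitem{Edixhoven}
B.~Edixhoven, \emph{N\'eron models and tame ramification}, Compositio Math. \textbf{81} (1992), 291--306.

\bibitem{Fujiki}
A.~Fujiki, \emph{On resolutions of cyclic quotient singularities}, Publ. Res. Inst. Math. Sci. \textbf{10} (1974), 293--328.

\bibitem{Hartshorne}
R.~Hartshorne, \emph{Algebraic geometry}, Graduate Texts in Mathematics 52, Springer, 1977.

\bibitem{HK}
Y.~Hu and S.~Keel, \emph{A GIT proof of W{\l}odarczyk's weighted factorization theorem}, arXiv:math/9904146.

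\bibitem{Kollar}
J.~Koll\'ar, \emph{Lectures on resolution of singularities}, Annals of Mathematics Studies 166, Princeton University Press, 2007.

\bibitem{LL}
M.~Larsen and V.~Lunts, \emph{Motivic measures and stable birational geometry}, Mosc. Math. J. \textbf{3} (2003), 85--95.

\bibitem{Morelli}
R.~Morelli, \emph{The birational geometry of toric varieties}, J. Algebraic Geom. \textbf{5} (1996), 751--782.

\bibitem{NO}
J.~Nicaise and J.~C.~Ottem, \emph{A refinement of the motivic volume, and specialization of birational types}, arXiv:2004.08161.

\bibitem{Thaddeus}
M.~Thaddeus, \emph{Geometric invariant theory and flips}, J. Amer. Math. Soc. \textbf{9} (1996), 691--723.

\bibitem{Wcob}
J.~W{\l}odarczyk, \emph{Birational cobordisms and factorization of birational maps}, J. Algebraic Geom. \textbf{9} (2000), 425--449.

\bibitem{Wtoroidal}
J.~W{\l}odarczyk, \emph{Toroidal varieties and the weak factorization theorem}, Invent. Math. \textbf{154} (2003), 223--331.

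\bibitem{Wsimple}
J.~W{\l}odarczyk, \emph{Simple constructive weak factorization}, arXiv:math/0601649.

\end{thebibliography}

\end{document}
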